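\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,booktabs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bb}{\bar\beta}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ppart}[1]{\par\smallskip\noindent\emph{#1.}\ }
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{KL}
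\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\sign}{sign}

\title[Sampling the SK model at every temperature]{Sampling the Sherrington--Kirkpatrick Model at Every Temperature in Stretched-Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, at every fixed inverse temperature $\beta$, simulated annealing samples the Gibbs measure of the Sherrington--Kirkpatrick model to total variation error $e^{-\sqrt n}$ in time $\exp(O(n^{3/4}\log^2n))$. Polynomial-time samplers are known for $\beta\le1$. For $\beta>1$, the best earlier bound was $\exp(n^{1-1/40000000})$, for Glauber dynamics started from an exact Gibbs sample. We also give a sampler with running time $\exp(O(n^{15/16}\log^2n))$ uniformly over $\beta\in[0,\infty]$. In particular, it finds the exact ground state.

The main step is a weak Poincar\'e inequality. An exact cancellation between the energy and the likelihood of a message-passing proposal produces paths in the hypercube with congestion $\exp(n^{1/2+o(1)})$. Log-concavity of the disorder, conditioned on two Gibbs samples, then spreads these paths over almost all orthogonal pairs.
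\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We show that simulated annealing samples the Sherrington--Kirkpatrick (SK) model throughout the spin glass phase in time $\exp(n^{3/4+o(1)})$. Let $A$ be an $n\times n$ GOE matrix, with variance $1/n$ off the diagonal and $2/n$ on it. For $\sigma\in\{-1,1\}^n$ put
\[
H_A(\sigma)=\tfrac12\ip{\sigma}{A\sigma},\qquad \mu_{\beta A}(\sigma)=\frac{e^{\beta H_A(\sigma)}}{Z(\beta A)},
\]
where $Z(\beta A)$ is the normalizing constant. At $\beta=\infty$ the measure is uniform on the maximizers of $H_A$.

\begin{theorem}\label{t:main}
There are absolute constants $C,n_0$ such that, for $n\ge n_0$ and any $\beta\in[0,\infty]$, possibly depending on $n$, the following hold with probability at least $1-n^{-\log n}$ over $A$.
\begin{enumerate}
\item If $\beta\le n^{1/10}$, simulated annealing (Algorithm~\ref{a:sa}) runs in time $\exp(C(1+\beta)^2n^{3/4}\log^2n)$, and its output is within $e^{-\sqrt n}$ of $\mu_{\beta A}$ in total variation.
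\item Algorithm~\ref{a:cold} runs in time $\exp(Cn^{15/16}\log^2n)$, and its output is within $e^{-\sqrt n}$ of $\mu_{\beta A}$ in total variation. For $\beta=\infty$ it therefore returns an exact maximizer of $H_A$ with probability at least $1-e^{-\sqrt n}$.
\end{enumerate}
\end{theorem}

The first part comes from a bound on the bottlenecks of Glauber dynamics. Write $P$ for its kernel and $\cE_A$ for its Dirichlet form, and set
\begin{equation}\label{e:N}
N=\bigl\lceil\exp\bigl(300(1+\beta)^2n^{3/4}\log^2n\bigr)\bigr\rceil .
\end{equation}

\begin{theorem}\label{t:wpi}
Let $n\ge n_0$, $0<\beta\le n^{1/10}$ and $\mu=\mu_{\beta A}$. With probability at least $1-e^{-\log^6n}$ over $A$, every $f:\{-1,1\}^n\to\mathbb R$ satisfies
\begin{equation}\label{e:wpi}
\Var_\mu(f)\le e^{270(1+\beta)^2n^{3/4}\log^2n}\,\cE_A(f)+e^{-2\sqrt n\log^4n}\osc(f)^2,
\end{equation}
and
\begin{equation}\label{e:typ}
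\sum_\sigma\mu(\sigma)\TV\bigl(P^N(\sigma,\cdot),\mu\bigr)\le e^{-\sqrt n}.
\end{equation}
\end{theorem}

\subsection{The spin glass phase and sampling}
For $\beta>1$, the form of Theorem~\ref{t:wpi} is forced. Glauber dynamics needs time at least $\exp(n^{1/10000})$ from a typical Gibbs state \cite{OAId}, so a stretched exponential is necessary in \eqref{e:typ}. For large $\beta$ it needs exponential time from the worst state \cite{Sel25}, so the last term of \eqref{e:wpi} cannot be removed. Disorder chaos also rules out stable sampling algorithms \cite{EMS22}.

We do not determine the optimal exponent. The barriers are predicted to have order $n^{1/3}$ \cite{RM89}, and we prove the upper bound $n^{3/4+o(1)}$.

\subsection{Sampling strategy}
Simulated annealing succeeds once a weak Poincar\'e inequality with a small error term holds at each intermediate temperature \cite{HMRW25}. We prove one with a \emph{proposal}, a random configuration $\sigma(A,\omega)$ built from the disorder and a Gaussian seed $\omega$. The proposal appears only in the analysis, and the algorithms never compute the Parisi measure.

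Outside a rare event, the law of the proposal is at most $e^{D}\mu$, with $D=n^{1/2+o(1)}$. Rotating the seed moves the proposal along a path in the hypercube. These paths carry a multicommodity flow, in the sense of \cite{Sin92}, that serves an $e^{-D}$ fraction of the demand $\mu\otimes\mu$. To serve the rest, we resample a fraction $\lambda$ of the disorder and average the resulting flows. This costs a factor $\exp(O(D/\lambda+\lambda n))$, which is $\exp(O(\sqrt{nD}))$ for the best $\lambda$.

\subsection{Technical challenges and contributions}
The closest earlier work is \cite{OAIe}, and the following ideas appear there:
\begin{itemize}
\item a proposal made of orthogonal Gaussian queries, which follows the Parisi diffusion and is continued beyond the Parisi support with independent noise;
\item log-concavity of the disorder given a Gibbs sample, combined with Gaussian smoothing, to reverse an entropy comparison;
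\item rotation of the Gaussian inputs to connect two proposals.
\end{itemize}
That proposal builds in turn on Bolthausen's conditioning method \cite{Bol14} and Montanari's incremental message passing \cite{Mon19}. We prove the forms of these steps that we need. Our contributions are as follows.

\ppart{Exact cancellation (\S\ref{s:site}, \S\ref{s:proposal})}
Our paths have $\exp(n^{1/2+o(1)})$ points. At that level of probability, separate concentration bounds for the energy and the log-likelihood each lose $n^{3/4}$. We show that their leading fluctuations cancel at every site, and that all remaining terms are $n^{1/2+o(1)}$.

\ppart{Conditioning on two samples (\S\ref{s:flow})}
We apply log-concavity to both endpoints of a path at once, with the success of the whole path included in the function being smoothed. Failed paths then need not be rare compared with the smoothing cost, and the argument controls sets of mass $e^{-\sqrt n}$. Control of small sets is what allows annealing from a uniform start.

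\ppart{Zero temperature (\S\ref{s:cold})}
Our bounds on logarithmic costs are polynomial in $\beta$, so annealing reaches $\beta=2n^{3/32}$. The states that matter at lower temperatures lie in one connected set, which is small enough to list.

\subsection{Prior work}
\ppart{High temperature}
Spectral conditions gave polynomial mixing for $\beta<1/4$ \cite{EKZ22}, and then up to $\beta\approx0.295$ \cite{AKV24}. Algorithmic stochastic localization gave Wasserstein guarantees for $\beta<1$ \cite{EMS22,Cel24}. Davies, Lee, Sandhu and Shi \cite{DLSS26} obtained vanishing total variation error for $\beta<1/2$, and theirs is the sampling theorem that we extend. Glauber dynamics was later shown to mix in that range and slightly beyond it \cite{Wan26,BLO26}. The range $\beta<1$ is covered by \cite{LSS26,DHMR26,HLY26,OAIa,OAIb}; see \cite{Li26} for external fields.

\ppart{Critical and low temperature}
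The mixing exponent at $\beta=1$ was found in \cite{OAIc}. For fixed $\beta>1$, \cite{OAIe} shows that the chain started from a typical Gibbs state reaches distance $1/4$ by time $\exp(n^{1-1/40000000})$. That theorem takes a Gibbs sample as its input. Both it and the present paper use Lopatto's theorem that the Parisi measure has interval support \cite{Lop26}.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lllll@{}}
\toprule
Work & Regime & Initialization & TV error & Time\\
\midrule
\cite{DLSS26} & $\beta<1/2$ & none needed & $o(1)$ & polynomial\\
\cite{LSS26} & $\beta<1$ & none needed & $o(1)$ & polynomial\\
\cite{DHMR26,HLY26} & $\beta<1$ & none needed & inverse polynomial & polynomial\\
\cite{OAIb} & $\beta<1$ & arbitrary & $o(1)$ & $O(n\log n)$ updates\\
\cite{OAIc} & $\beta=1$ & arbitrary & constant & $n^{5/3+o(1)}$ updates\\
\cite{OAIe} & fixed $\beta>1$ & Gibbs sample & $1/4$ & $\exp(n^{1-1/40000000})$\\
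\midrule
This work & any fixed $\beta$ & none needed & $e^{-\sqrt n}$ & $\exp(n^{3/4+o(1)})$\\
This work & all $\beta\in[0,\infty]$ & none needed & $e^{-\sqrt n}$ & $\exp(n^{15/16+o(1)})$\\
\bottomrule
\end{tabular}
\medskip
\caption{Total variation guarantees for the zero-field SK model.}
\end{table}

\subsection{Organization of paper}
\S\ref{s:setup} gives the algorithms and three desiderata for the proposal. \S\ref{s:flow} derives the weak Poincar\'e inequality from them, and \S\ref{s:site} and \S\ref{s:proposal} prove them. \S\ref{s:cold} treats very low temperatures, and \S\ref{s:final} completes the proofs.

\subsection{Notation}
The letters $C,C_1,C_2$ denote absolute constants, and $n$ is larger than an absolute constant. We write $|\cdot|$ for the Euclidean norm, $\osc(f)=\max f-\min f$, and
\[
\bb=1+\beta,\qquad D=\bb^2\sqrt n\log^4n .
\]
An ordered pair $x=(\sigma,\tau)$ is \emph{orthogonal}, written $\sigma\perp\tau$, if its Hamming distance is $\lfloor n/2\rfloor$. Sums over $x$ run over orthogonal pairs, and sums over $e$ run over edges of the hypercube. The differences of $f$ between the two endpoints are $\nabla_xf$ and $\nabla_ef$. A variable $X$ is \emph{$s$-subgaussian} if $\E e^{zX}\le e^{sz^2/2}$ for all real $z$. Running times count arithmetic operations.

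\section{Annealing, paths and sampling}\label{s:setup}

\subsection{Glauber dynamics and the disorder}
A Glauber update resamples a uniformly chosen spin from its conditional law under $\mu=\mu_{\beta A}$. Its kernel is an average of orthogonal projections in $L^2(\mu)$, so $0\preceq P\preceq I$. The Dirichlet form is
\[
\cE_A(f)=\ip f{(I-P)f}_\mu=\sum_ec_e(A)(\nabla_ef)^2,\qquad
c_{\{\sigma,\tau\}}(A)=\frac1n\cdot\frac{\mu(\sigma)\mu(\tau)}{\mu(\sigma)+\mu(\tau)}.
\]
Note that $c_{\{\sigma,\tau\}}\ge\min(\mu(\sigma),\mu(\tau))/(2n)$ and $\sum_ec_e\le1$.

We equip symmetric matrices with the norm $\sqrt{n/2}\,\|\cdot\|_F$. In this norm $A$ is a standard Gaussian vector and $A\mapsto H_A(\sigma)$ is $\sqrt{n/2}$-Lipschitz. Hence $\log Z(\beta A)$ is convex and $\beta\sqrt{n/2}$-Lipschitz. It follows that $\log\mu_{\beta A}(\sigma)$ is \emph{concave} in $A$, and that both it and $\log c_e(A)$ are $\beta\sqrt{2n}$-Lipschitz. We use the standard bound $\P(\|A\|_{\rm op}>3)\le2e^{-n/4}$ and the following form of Gaussian concentration.

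\begin{fact}[see \cite{BL00}]\label{f:conc}
Suppose $\nu$ has density proportional to $\exp(-|z|^2/(2\lambda)-V(z))$, where $V$ is convex with values in $(-\infty,\infty]$. If $F$ is $L$-Lipschitz, then $F-\E_\nu F$ is $\lambda L^2$-subgaussian under $\nu$.
\end{fact}

\subsection{Algorithms}

\begin{algo}[Simulated annealing]\label{a:sa}
Draw a uniform configuration. For $j=1,\dots,n^2$, apply $N$ Glauber updates at inverse temperature $j\beta/n^2$, with $N$ as in \eqref{e:N}. Output the final configuration.
\end{algo}

\begin{algo}[Annealing followed by search]\label{a:cold}
Let $\beta_0=n^{3/32}$. If $\beta\le2\beta_0$, run Algorithm~\ref{a:sa}. Otherwise:
\begin{enumerate}
\item Run Algorithm~\ref{a:sa} at inverse temperature $2\beta_0$ to obtain $\sigma_0$.
\item Use breadth-first search to list the connected component of $\sigma_0$ in $\{\tau:H_A(\tau)\ge H_A(\sigma_0)-n\log n/\beta_0\}$. If the list exceeds $\exp(n^{15/16}\log^2n)$ points, stop and output $\sigma_0$.
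\item Output a listed point with probability proportional to $e^{\beta H_A}$. If $\beta=\infty$, output a uniform listed maximizer.
\end{enumerate}
\end{algo}

\subsection{Desiderata}
\begin{proposition}\label{p:des}
Let $0<\beta\le n^{1/10}$. There are a centered Gaussian seed $\omega$ independent of $A$, a measurable map $\sigma(A,\omega)\in\{-1,1\}^n$, a measurable set of \emph{good} pairs $(A,\omega)$, and an even integer $T\le e^{D/100}$ with the following properties.
\begin{enumerate}
\item[(d1)] \textup{(Domination)} For all $A$ and $\tau$,
\[
\P_\omega\bigl((A,\omega)\text{ is good},\ \sigma(A,\omega)=\tau\bigr)\le e^{D/5}\mu_{\beta A}(\tau).
\]
\item[(d2)] \textup{(Paths)} For independent seeds $\omega,\omega'$ and $0\le j\le T$, put
\[
\omega_j=\cos(\pi j/T)\,\omega+\sin(\pi j/T)\,\omega',\qquad\tau_j=\sigma(A,\omega_j).
\]
Let $\cG=\cG(\omega,\omega')$ be the event that every $(A,\omega_j)$ is good, consecutive $\tau_j$ differ in at most one spin, and $\tau_T=-\tau_0$. Then $\P(\cG)\ge1-e^{-\log^7n}$.
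\item[(d3)] \textup{(Heavy outputs)} If $\beta>1$ and $(A,\omega)$ is good, then $\mu_{\beta A}(\sigma(A,\omega))\ge e^{-C_1n/\beta^2}$.
\end{enumerate}
\end{proposition}

Let $\Omega_\beta=\{A:\P(\cG\mid A)\ge1/2\}$. By (d2) and Markov's inequality, $\P(\Omega_\beta^c)\le2e^{-\log^7n}$. On $\cG$, the distance from a fixed $\sigma$ to $\tau_j$ moves from some $d$ to $n-d$ in steps of size at most one. Thus
\begin{equation}\label{e:ivt}
\text{on }\cG,\text{ every configuration is orthogonal to some }\tau_j .
\end{equation}

\section{From paths to a weak Poincar\'e inequality}\label{s:flow}

This section deduces \eqref{e:wpi} from (d1) and (d2). For an orthogonal pair $x=(\sigma,\tau)$, set
\[
p_x(A)=\mu_{\beta A}(\sigma)\mu_{\beta A}(\tau),\qquad\cO_A(f)=\sum_xp_x(A)(\nabla_xf)^2 .
\]

\subsection{Orthogonal pairs}
Fix $A$. By (d1), the probability that $\cG$ holds and a given step crosses $e=\{\sigma,\tau\}$ is at most $2e^{D/5}\min(\mu(\sigma),\mu(\tau))\le4ne^{D/5}c_e$. Cauchy--Schwarz along the path gives
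\begin{equation}\label{e:path}
\E\Bigl[\one_{\cG}\max_j\bigl(f(\tau_j)-f(\tau_0)\bigr)^2\Bigm|A\Bigr]\le4nT^2e^{D/5}\cE_A(f)\le e^{D/4}\cE_A(f).
\end{equation}

\begin{lemma}[Reduction to orthogonal pairs]\label{l:orth}
If $A\in\Omega_\beta$, then $\Var_\mu(f)\le e^D(\cO_A(f)+\cE_A(f))$ for all $f$.
\end{lemma}

\begin{proof}
On $\cG$, \eqref{e:ivt} gives
\[
\Var_\mu(f)\le\sum_\sigma\mu(\sigma)(f(\sigma)-f(\tau_0))^2
\le2\sum_j\sum_{\sigma\perp\tau_j}\mu(\sigma)(f(\sigma)-f(\tau_j))^2+2\max_j(f(\tau_j)-f(\tau_0))^2 .
\]
Multiply by $\one_\cG$ and average over the seeds. By (d1) and \eqref{e:path},
\[
\tfrac12\Var_\mu(f)\le2(T+1)e^{D/5}\cO_A(f)+2e^{D/4}\cE_A(f).\qedhere
\]
\end{proof}

\begin{lemma}[A partial flow]\label{l:partial}
There are functions $0\le\varphi_x\le p_x$ such that $\E\varphi_x(A)\ge e^{-D}\E p_x(A)$ for every $x$, and
\begin{equation}\label{e:partial}
\sum_x\varphi_x(A)(\nabla_xf)^2\le\cE_A(f)\qquad\text{for all }A\text{ and }f.
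\end{equation}
\end{lemma}

\begin{proof}
Take a third independent seed $\omega''$ and let $\cG^*=\cG(\omega'',\omega)\cap\cG(\omega,\omega')$. On $\cG^*$, let $j_*$ be the first index with $\tau_{j_*}\perp\sigma(A,\omega'')$. Define
\[
\varphi_{(\sigma,\tau)}(A)=e^{-D/2}\,\P\bigl(\cG^*,\ \sigma(A,\omega'')=\sigma,\ \tau_{j_*}=\tau\bigm|A\bigr).
\]
For each fixed $j$, the seeds $\omega''$ and $\omega_j$ are independent. Hence (d1) gives $\varphi_x\le e^{-D/2}(T+1)e^{2D/5}p_x\le p_x$. The path for $(\omega'',\omega)$ joins $\sigma(A,\omega'')$ to $\tau_0$ in its first half, and the path for $(\omega,\omega')$ joins $\tau_0$ to $\tau_{j_*}$. By \eqref{e:path}, the left side of \eqref{e:partial} is at most $4e^{-D/4}\cE_A(f)$. Also $\sum_x\E\varphi_x=e^{-D/2}\P(\cG^*)\ge e^{-D}$.

Now replace $\varphi_x(A)$ by the average of $\varphi_{Ox}(OAO^{\mathsf T})$ over all signed permutation matrices $O$. This preserves the three properties just proved, because the law of $A$ is invariant and $\mu$ and $\cE$ are equivariant. The group acts transitively on orthogonal pairs, so neither $\E\varphi_x$ nor $\E p_x$ now depends on $x$. Since $\sum_xp_x\le1$, their ratio is at least $e^{-D}$.
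\end{proof}

\subsection{Resampling the disorder}
Let $0<\lambda<1$ and write $A=\sqrt{1-\lambda}\,Y+\sqrt\lambda\,A'$, where $Y,A'$ are independent GOE matrices. For a function $F$ of $A$, put $\bar F=\E[F(A)\mid Y]$.

\begin{lemma}[From an average bound to a typical bound]\label{l:spread}
Let $p$ be positive, bounded and log-concave. Suppose $0\le\varphi\le p$ and $\E\varphi\ge e^{-\kappa}\E p$, where $\kappa\ge1$. Then
\[
\E\bigl[p(A)\one\{\bar\varphi<e^{-18\kappa/\lambda}\bar p\}\bigr]\le e^{-\kappa}\E p .
\]
\end{lemma}

\begin{proof}
The ratio $a=\bar\varphi/\bar p\in(0,1]$ is a smooth function of $Y$.

\ppart{A gradient bound}
Let $\nu_p$ and $\nu_\varphi$ be the conditional law of $A$ given $Y$, reweighted by $p$ and by $\varphi$ respectively. Let $m_p,m_\varphi$ be their means. Differentiating the Gaussian kernel gives
\[
\nabla\log a=\frac{\sqrt{1-\lambda}}\lambda(m_\varphi-m_p).
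\]
Since $d\nu_\varphi/d\nu_p\le1/a$, we have $\KL(\nu_\varphi\|\nu_p)\le\log(1/a)$. By Fact~\ref{f:conc}, centered unit linear forms are $\lambda$-subgaussian under $\nu_p$. The variational formula for relative entropy then gives $|m_\varphi-m_p|\le\sqrt{2\lambda\log(1/a)}$. Therefore $v=\sqrt{1+\log(1/a)}$ is $(2\lambda)^{-1/2}$-Lipschitz.

\ppart{Concentration}
Let $\mathbb Q$ be the law of $(Y,A')$ reweighted by $p(A)$. By Fact~\ref{f:conc}, each tail of $v-\E_{\mathbb Q}v$ at distance $z$ has probability at most $e^{-\lambda z^2}$. Since $\E_{\mathbb Q}a\ge e^{-\kappa}$, the event $\{a\ge e^{-\kappa}/2\}$ has $\mathbb Q$-probability at least $e^{-\kappa}/2\ge e^{-2\kappa}$. On this event $v\le\sqrt{3\kappa}$, so $\E_{\mathbb Q}v\le\sqrt{3\kappa}+\sqrt{2\kappa/\lambda}$. With $\mathbb Q$-probability at least $1-e^{-\kappa}$, it follows that
\[
\log(1/a)\le v^2\le(\sqrt3+\sqrt2+1)^2\kappa/\lambda\le18\kappa/\lambda.\qedhere
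\]
\end{proof}

\begin{proposition}\label{p:wpi}
Inequality \eqref{e:wpi} holds for all $f$ with probability at least $1-e^{-\log^6n}$.
\end{proposition}

\begin{proof}
Set $L=3\bb\sqrt n$, $\kappa=4D$ and $\lambda=\sqrt\kappa/L<1$. Then
\[
\Delta:=\kappa/\lambda=\lambda L^2=6\bb^2n^{3/4}\log^2n\ge\kappa .
\]
Let $F$ be any of the functions $p_x$ or $c_e$. Given $Y$, the function $\log F$ is $\sqrt\Delta$-Lipschitz in $A'$. If $\ell$ is its conditional mean, then $\bar F\ge e^\ell$ and $\E[F^z\mid Y]\le e^{z\ell+z^2\Delta/2}$. Taking $z=2$ and $z=\pm1$ and using Markov's inequality,
\begin{equation}\label{e:ratio}
\E\bigl[F\one\{F>e^{3\Delta}\bar F\}\mid Y\bigr]\le e^{-\Delta}\bar F,\qquad
\P\bigl(\bar F>e^{23\Delta}F\mid Y\bigr)\le e^{-22\Delta}.
\end{equation}

Call a pair $x$ exceptional if $p_x>e^{3\Delta}\bar p_x$ or $\bar\varphi_x<e^{-18\Delta}\bar p_x$. Call an edge $e$ exceptional if $\bar c_e>e^{23\Delta}c_e$. Put
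\[
R=\sum_{x\text{ exceptional}}p_x+e^{21\Delta}\sum_{e\text{ exceptional}}\bar c_e .
\]
Each $p_x$ is log-concave. Lemmas~\ref{l:partial} and~\ref{l:spread} and \eqref{e:ratio} give $\E R\le e^{-\kappa}+2e^{-\Delta}\le3e^{-4D}$. So $R\le e^{-3D}$ with probability at least $1-3e^{-D}$.

Averaging \eqref{e:partial} over $A'$ gives $\sum_x\bar\varphi_x(\nabla_xf)^2\le\sum_e\bar c_e(\nabla_ef)^2$ for every $Y$ and every $f$. Pairs that are not exceptional satisfy $p_x\le e^{21\Delta}\bar\varphi_x$. Hence, simultaneously for all $f$,
\[
\cO_A(f)\le e^{44\Delta}\cE_A(f)+R\osc(f)^2 .
\]
On $\Omega_\beta\cap\{R\le e^{-3D}\}$, Lemma~\ref{l:orth} now yields $\Var_\mu(f)\le e^{45\Delta}\cE_A(f)+e^{-2D}\osc(f)^2$. This is a property of $A$ alone, and it implies \eqref{e:wpi}.
\end{proof}

\section{The Parisi diffusion and an exact cancellation}\label{s:site}

In this section all processes are scalar. They describe one coordinate of the proposal.

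\subsection{Inputs from the Parisi theory}
For $\beta>1$, let $\zeta$ be the distribution function of the Parisi measure, and let $q$ be the largest point of its support. For $\beta\le1$, let $\zeta\equiv1$ and $q=0$. Let $\Phi$ solve
\[
\Phi_r+\tfrac{\beta^2}2\bigl(\Phi_{xx}+\zeta(r)\Phi_x^2\bigr)=0,\qquad\Phi(1,x)=\log2\cosh x .
\]
For $r\ge q$ we have $\zeta(r)=1$ and $\Phi(r,x)=\log2\cosh x+\beta^2(1-r)/2$. We use these formulas for $r>1$ as well. With $W^\circ$ a Brownian motion, define
\[
dX_r^\circ=\beta^2\zeta(r)\Phi_x(r,X_r^\circ)\,dr+\beta\,dW_r^\circ,\quad X_0^\circ=0,\qquad\Gamma(r)=\E\Phi_x(r,X_r^\circ)^2 .
\]

\begin{fact}\label{f:parisi}
The following hold.
\begin{enumerate}
\item \textup{(\cite{AC15,JT16}; collected in \cite[\S2]{Lop26})} The function $\Phi$ is even in $x$, with $|\Phi_x|\le1$ and $0<\Phi_{xx}\le1$. It\^o's formula applies to $\Phi$ and its spatial derivatives. Along $X^\circ$ it gives $d\Phi_x=\beta\Phi_{xx}\,dW^\circ$ and $d\,\E\Phi_{xx}=-\zeta\Gamma'\,dr$, where $\Gamma'=\beta^2\E\Phi_{xx}^2$ is continuous.
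\item \textup{(Guerra \cite{Gue03})} For all $n$, $\E\log Z(\beta A)\le n\cP$, where $\cP=\Phi(0,0)-\frac{\beta^2}2\int_0^1r\zeta(r)\,dr$.
\item \textup{(Lopatto \cite[Theorem 1.1]{Lop26})} For $\beta>1$, the Parisi measure has support $[0,q]$ with $0<q<1$. The optimality condition on the support \cite{AC15} thus gives $\Gamma(r)=r$ on $[0,q]$.
\end{enumerate}
\end{fact}

Let $\ent(z)$ be the entropy of a sign with mean $z$. The first part of the next lemma is essentially the scalar tail bound of \cite{OAIe}, whose method comes from \cite{Lop26}.

\begin{lemma}\label{l:tail}
For $r>q$ we have $0<\Gamma'(r)<1$ and $1-\Gamma(r)\le e^{-\beta^2(r-q)/2}$. If $\beta>1$, then also $1-q\ge\beta^{-2}$ and $\E\ent(\tanh X^\circ_q)\le C\beta^{-2}$.
\end{lemma}

\begin{proof}
Let $r\ge q$ with $r>0$. By Girsanov's theorem and the equation for $\Phi$, the law of $X^\circ$ on $[0,r]$ has density
\[
\exp\Bigl(\int_0^r\zeta(s)\,d\Phi(s,X_s)\Bigr)=\exp\Bigl(\Phi(r,X_r)-\int_{[0,q]}\Phi(s,X_s)\,d\zeta(s)\Bigr)
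\]
with respect to the law of $\beta W^\circ$. Write the path as $sX_r/r$ plus an independent bridge. Since $\Phi$ is even and convex, Pr\'ekopa's theorem, applied to Riemann sums for the last integral, shows that $X^\circ_r$ has density $\psi(x)\cosh x$ with $\psi$ even and log-concave. In particular $\psi$ is nonincreasing in $|x|$. For $F$ even and nondecreasing in $|x|$, Chebyshev's correlation inequality gives
\begin{equation}\label{e:cheb}
\frac{\E[F(X^\circ_r)\sech^4X^\circ_r]}{\E\sech^4X^\circ_r}=\frac{\int F\psi\sech^3}{\int\psi\sech^3}\le\frac{\int F\sech^3}{\int\sech^3}.
\end{equation}
For $F=\tanh^2$ the right side is $1/4$. By It\^o's formula, for $r>q$,
\[
\Gamma''(r)=\beta^4\,\E\bigl[(6\tanh^2X^\circ_r-2)\sech^4X^\circ_r\bigr]<0 .
\]
Since $\Gamma'(q)=\min(1,\beta^2)$, this gives $\Gamma'<1$. It\^o's formula also gives $\frac d{dr}\E\sech X^\circ_r=-\frac{\beta^2}2\E\sech X^\circ_r$, and $1-\Gamma(r)=\E\sech^2X^\circ_r\le\E\sech X^\circ_r$.

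For $\beta>1$ we have $\E\sech^4X^\circ_q=\beta^{-2}$, so $1-q=\E\sech^2X^\circ_q\ge\beta^{-2}$. Finally, $\ent(\tanh x)\le C\sech^{3/2}x$, and we apply \eqref{e:cheb} with $F=\cosh^{5/2}$.
\end{proof}

\subsection{The process at one site}
Fix $0<\beta\le n^{1/10}$ and set
\[
K=\lceil\sqrt n/\bb\rceil,\qquad u=10K\log n,\qquad\rho=\sqrt{K\log^3n/n},\qquad r_*=1-\rho,\qquad h=r_*/K .
\]
Then $h\le\rho$ and $\beta^2\rho<1$, so $r_*>q$. By Lemma~\ref{l:tail}, $\Gamma$ has an inverse $\theta:[0,1)\to[0,\infty)$. The clock $t(r)=\beta^2(\theta(r)-r)$ vanishes on $[0,q]$ and is strictly increasing afterwards. Moreover $t_*:=t(r_*)\le2\log(1/\rho)\le\log n$.

Let $W,B$ be independent Brownian motions and let $\xi$ be an independent standard Gaussian. For $0\le r\le r_*$, solve
\begin{equation}\label{e:site}
X_r=\beta W_r+B_{t(r)}+\beta^2\int_0^r\zeta(s)U_s\,d\theta(s),\qquad U_r=\Phi_x(r,X_r).
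\end{equation}
The drift is Lipschitz, so there is a unique solution for each continuous driving path. Let $V=\operatorname{erf}(\xi/\sqrt2)$, which is uniform on $(-1,1)$. Put $\sigma=\sign(U_{r_*}-V)$, and set $U_r=\sigma$ for $r_*<r\le1$.

The process $X$ has the law of $X^\circ\circ\theta$. Hence $U$ is a martingale on $[0,1]$, with $\E U_r^2=r$ for $r\le r_*$. For such $r$ we also have $\E\Phi_{xx}(r,X_r)=\int_r^1\zeta$. Indeed, both sides equal $1-r$ when $r\ge q$, and both have derivative $-\zeta$ when $r<q$. Therefore
\begin{equation}\label{e:w}
\E[\sigma W_r]=\int_0^rw(s)\,ds,\qquad w(r):=\beta\int_r^1\zeta .
\end{equation}
The function $w$ is nonincreasing and $\beta$-Lipschitz, and $w(0)=\sqrt{\Gamma'(0)}\le1$.

For $k\le K$ define
\[
M_k=U_{kh},\qquad d_k=M_k-M_{k-1},\qquad v_k=\sigma-M_k,\qquad g_k=W_{kh}-W_{(k-1)h},
\]
and let $d_{K+1}=v_K$. Given the past, $d_k$ is $s_k$-subgaussian, where $s_k=\beta^2(\theta(kh)-\theta((k-1)h))$ for $k\le K$ and $s_{K+1}=1$. For $q\le r\le r_*$, Jensen's inequality gives $\Gamma'(\theta(r))\ge\beta^2(1-r)^2$. Thus
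\begin{equation}\label{e:s}
h\le s_k\le h\rho^{-2}\quad(k\le K),\qquad S:=\sum_{k\le K+1}s_k\le\beta^2+\log n+1 .
\end{equation}

\subsection{Energy against likelihood}
Let $y_r=B_{t(r)}+\int_0^rU_s\,dt(s)$ and $w_k=w(kh)$. Define
\begin{align*}
\Lambda&=\int_0^{r_*}U\,dy-\frac12\int_0^{r_*}U^2\,dt+\log\frac{1+\sigma U_{r_*}}2-\sigma y_{r_*}+\frac{t_*}2,\\
J&=\sum_{k=1}^{K-1}\Bigl[g_{k+1}v_k+\frac{w_k}2\bigl(v_{k-1}^2-v_k^2-h\bigr)\Bigr].
\end{align*}
These will be the contributions of one site to the log-likelihood and to the energy. The next lemma shows that $\beta J-\Lambda$ is constant apart from discretization errors. Let $\widehat U_r=M_k$ with $k=\min(\lfloor r/h\rfloor,K-1)$.

\begin{lemma}[Cancellation]\label{l:cancel}
Almost surely, $\beta J-\Lambda\ge\cP+\beta(R_1-R_2)$, where
\[
R_1=\int_0^{r_*}(U-\widehat U)\,dW-\sigma W_h,\qquad
R_2=\frac\beta2\int_0^1\zeta\,\bigl[(\sigma-\widehat U)^2-(\sigma-U)^2\bigr]dr .
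\]
Moreover, $\E R_1\ge-h$ and $\|R_1\|_p\le Cp\sqrt{hS}$ for $p\ge2$, while
\[
\E R_2\le h+\beta\rho^2,\qquad|R_2|\le2,\qquad\|R_2\|_2\le C(\sqrt h+\rho).
\]
\end{lemma}

\begin{proof}
\ppart{The continuous identity}
We have $dX=\beta\,dW+dy+\beta^2\zeta U\,dr$. By It\^o's formula, with all integrals over $[0,r_*]$,
\[
\Phi(\theta(r_*),X_{r_*})-\Phi(0,0)=\beta\int U\,dW+\int U\,dy+\frac{\beta^2}2\int\zeta U^2\,dr-\frac12\int U^2\,dt .
\]
The explicit form of $\Phi$ beyond $q$ gives
\[
\Phi(\theta(r_*),X_{r_*})=\sigma X_{r_*}-\log\frac{1+\sigma U_{r_*}}2+\frac{\beta^2\rho-t_*}2 .
\]
Substitute $X_{r_*}=\beta W_{r_*}+y_{r_*}+\beta^2\int\zeta U\,dr$ and use $2\sigma U-U^2=1-(\sigma-U)^2$. Since $U=\sigma$ and $\zeta=1$ on $(r_*,1]$, we obtain
\begin{equation}\label{e:exact}
\Lambda+\Phi(0,0)=\beta\sigma W_{r_*}-\beta\int_0^{r_*}U\,dW+\frac{\beta^2}2\int_0^1\zeta\,\bigl[1-(\sigma-U)^2\bigr]dr .
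\end{equation}

\ppart{The discrete identity}
The definition of $\widehat U$ and summation by parts give
\begin{align*}
\sum_{k=1}^{K-1}g_{k+1}v_k&=\sigma W_{r_*}-\int_0^{r_*}\widehat U\,dW-\sigma W_h,\\
\sum_{k=1}^{K-1}w_k(v_{k-1}^2-v_k^2)&=\beta\int_0^1\zeta\,\bigl[1-(\sigma-\widehat U)^2\bigr]dr .
\end{align*}
Subtracting \eqref{e:exact} from $\beta J$ yields
\[
\beta J-\Lambda=\Phi(0,0)-\frac{\beta h}2\sum_{k=1}^{K-1}w_k+\beta(R_1-R_2).
\]
The inequality follows from $h\sum_kw_k\le\int_0^1w=\beta\int_0^1r\zeta(r)\,dr$.

\ppart{The remainders}
By \eqref{e:w}, $\E R_1\ge-h$. On the $k$th step, $\|U_r-\widehat U_r\|_p^2\le Cps_k$. The Burkholder--Davis--Gundy inequality for continuous martingales has constant $C\sqrt p$, so $\|R_1\|_p\le Cp\sqrt{hS}$.

The bracket in $R_2$ has absolute value at most $4\min(1,|U_r-\widehat U_r|)$. Its mean is $\E(U_r-\widehat U_r)^2$, which is at most $h$ for $r\le r_*$ and at most $2\rho$ afterwards. The bounds on $R_2$ follow from $\beta\int_0^1\zeta\le1$ and $\beta\sqrt\rho\le1$.
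\end{proof}

\begin{lemma}\label{l:Lambda}
For $p\ge1$, $\|\Lambda\|_p\le Cp\log n$. If $\beta>1$, then $\E\Lambda\ge-C\beta^{-2}$.
\end{lemma}

\begin{proof}
The first claim follows from $|U|\le1$, $t_*\le\log n$, and $\P(\frac{1+\sigma U_{r_*}}2\le z)\le2z$. For the second, It\^o's formula gives $\E[\sigma y_{r_*}]=t_*$, so
\[
-\E\Lambda=\E\ent(U_{r_*})+\frac12\int_q^{r_*}(1-r)\,dt(r)\le\E\ent(U_{r_*})+\frac{\beta^2}2\int_q^{r_*}(1-r)\,d\theta(r)=\E\ent(U_q).
\]
The last equality is It\^o's formula with $\ent''(z)=-1/(1-z^2)$. Apply Lemma~\ref{l:tail}.
\end{proof}

\section{Properties of the proposal}\label{s:proposal}

\subsection{Construction}
The seed is $\omega=(W',B,\xi)$. Here $W'$ and $B$ are Brownian motions in $\mathbb R^n$ on $[0,r_*]$ and $[0,t_*]$, the vector $\xi\in\mathbb R^n$ is standard Gaussian, and the three are independent. Let $\|\omega\|_\infty$ be the supremum of the absolute values of all their coordinates. Let $g_k'$ be the increments of $W'$, and set $m=\sqrt{nh}$.

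We run \eqref{e:site} at all $n$ sites, so $X,U,M_k,d_k,v_k,g_k,\sigma$ now denote vectors. The driving path $W$ is built from $A$ one step at a time. On $[0,h]$, let $W=W'$. At time $kh$, for $1\le k<K$, define
\[
e_k=\frac{\Pi_{k-1}^\perp d_k}{|\Pi_{k-1}^\perp d_k|},
\]
where $\Pi_k$ is the projection onto the span of $e_1,\dots,e_k$ and $\Pi_k^\perp=I-\Pi_k$. If the denominator vanishes, choose a unit vector in the range of $\Pi_{k-1}^\perp$ by a fixed measurable rule. For $r\in[kh,(k+1)h]$, put
\begin{equation}\label{e:W}
W_r-W_{kh}=W'_r-W'_{kh}+\frac{r-kh}h\,\Pi_k^\perp\bigl(mAe_k-g'_{k+1}\bigr).
\end{equation}
Thus $g_{k+1}=\Pi_kg'_{k+1}+m\Pi_k^\perp Ae_k$. The final vector of signs is $\sigma(A,\omega)$. Write $\mathbf\Lambda=\sum_i\Lambda_i$, $\mathbf J=\sum_iJ_i$ and $\eta_k=\ip{e_k}{Ae_k}$.

\begin{lemma}[Exact law]\label{l:iid}
Under the joint law of $(A,\omega)$, the $n$ sites are independent copies of the process of \S\ref{s:site}. The $\eta_k$ are independent $\mathcal N(0,2/n)$ variables. Given all site processes, the compression of $A$ to the range of $\Pi_{K-1}^\perp$ is distributed as the compression of an independent GOE matrix.
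\end{lemma}

\begin{proof}
Let $\cF_k$ be generated by $(W_r,B_{t(r)})_{r\le kh}$ and $\eta_1,\dots,\eta_{k-1}$. We show by induction that, given $\cF_k$, the compression of $A$ to the range of $\Pi_{k-1}^\perp$ is a GOE compression, independent of the unused parts of the seed. This is clear for $k=1$.

The vector $e_k$ is $\cF_k$-measurable. By rotation invariance, $\eta_k$, $\Pi_k^\perp Ae_k$ and $\Pi_k^\perp A\Pi_k^\perp$ are conditionally independent. Their laws are $\mathcal N(0,2/n)$, $\mathcal N(0,\Pi_k^\perp/n)$ and that of a GOE compression. Hence $g_{k+1}$ is conditionally $\mathcal N(0,hI)$, and \eqref{e:W} fills in the step with an independent Brownian bridge. This completes the induction and shows that $W$ is a Brownian motion independent of $(B,\xi)$.
\end{proof}

\begin{lemma}[Likelihood]\label{l:lik}
For all $A$, $\tau$ and $\ell\in\mathbb R$, $\ \P_\omega(\sigma(A,\omega)=\tau,\ \mathbf\Lambda\le\ell)\le e^\ell$.
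\end{lemma}

\begin{proof}
Fix $W'$ as well as $A$. For $r\le r_*$, the vector $U_r$ is then a bounded functional of $(y_s)_{s\le r}$. Let $\gamma$ be the law of $B\circ t$. By Girsanov's theorem, the density of $(y,\sigma)$ with respect to $\gamma$ times counting measure is
\[
\exp\Bigl(\int\ip U{dy}-\frac12\int|U|^2dt\Bigr)\prod_i\frac{1+\sigma_iU_{r_*,i}}2=e^{\mathbf\Lambda}\,e^{\ip\sigma{y_{r_*}}-nt_*/2}.
\]
For $\sigma=\tau$ fixed, the last factor has $\gamma$-integral one.
\end{proof}

\subsection{The energy of the proposal}
We say that an event is \emph{overwhelming} if it fails with probability at most $n^Ce^{-5u}$. Since $u\ge K$, a net argument gives the following standard estimate, which we also use conditionally.
\begin{enumerate}
\item[(N)] Suppose every unit linear form of a random vector in dimension at most $K$ is $s$-subgaussian. Then its squared norm is at most $Csu$ on an overwhelming event.
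\end{enumerate}

\begin{proposition}\label{p:energy}
On an overwhelming event, $|\Pi_{k-1}^\perp d_k|\ge1$ for all $k<K$, and
\begin{equation}\label{e:energy}
\mathbf\Lambda\le\beta H_A(\sigma)-n\cP+D/10 .
\end{equation}
\end{proposition}

\begin{proof}
Every estimate below holds on an overwhelming event. Sums over $k$ run from $1$ to $K-1$.

\ppart{An exact expansion}
Since $M_k$ lies in the range of $\Pi_k$, we have $\Pi_k^\perp\sigma=\Pi_k^\perp v_k$. Put
\[
a_k=\ip\sigma{e_k},\qquad b_k=\ip{Ae_k}{\Pi_k^\perp\sigma}=\frac1m\ip{g_{k+1}}{\Pi_k^\perp v_k},\qquad\pi_k=|\Pi_kv_k|^2 .
\]
Then $H_A(\sigma)=\sum_k(a_kb_k+\frac12a_k^2\eta_k)+H_A(\Pi_{K-1}^\perp\sigma)$. We use the identities
\begin{align*}
a_kb_k&=mb_k+\tfrac{w_k}2(a_k^2-m^2)-\tfrac{w_k}2(a_k-m)^2+(a_k-m)(b_k-mw_k),\\
a_k^2&=|v_{k-1}|^2-|v_k|^2+\pi_k-\pi_{k-1}.
\end{align*}
The $w_k\in[0,1]$ are nonincreasing and $\pi_0=0$, so $\sum_kw_k(\pi_k-\pi_{k-1})\ge0$. Therefore
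\begin{multline}\label{e:expand}
H_A(\sigma)-\mathbf J\ge-\sum_k(a_k-m)^2-\frac12\sum_k(b_k-mw_k)^2\\
-\sum_k\ip{\Pi_kg_{k+1}}{v_k}+\frac12\sum_ka_k^2\eta_k+H_A(\Pi_{K-1}^\perp\sigma).
\end{multline}
We bound these terms in turn. Given $\cF_k$, each of $v_k,g_{k+1},d_{k+1}$ has independent centered coordinates. By (N),
\begin{equation}\label{e:proj}
|\Pi_kv_k|^2\le Cu,\qquad|\Pi_kg_{k+1}|^2\le Chu,\qquad|\Pi_kd_{k+1}|^2\le Cs_{k+1}u .
\end{equation}

\ppart{The coefficients $a_k$}
We have $a_k=|\Pi_{k-1}^\perp d_k|+\ip{v_k}{e_k}$. A coordinate of $d_k$ has variance $h$ and is $s_k$-subgaussian, with $s_k\le nh$. Splitting according to whether its square exceeds $4s_k\log n$ gives
\[
\E d_{k,i}^{2p}\le p!\,(Cs_k\log n)^{p-1}h\qquad(p\ge2).
\]
By Bernstein's inequality, $\bigl||d_k|^2-m^2\bigr|\le m\sqrt z+z$ with $z=Cs_ku\log n$. This implies $(|d_k|-m)^2\le4z$. Together with \eqref{e:proj}, we get
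\begin{equation}\label{e:norm}
\bigl(|\Pi_{k-1}^\perp d_k|-m\bigr)^2\le Cs_ku\log n .
\end{equation}
By \eqref{e:s} and the choice of $\rho$, the right side is at most $Cm^2/\log n$. Hence $|\Pi_{k-1}^\perp d_k|\ge m/2\ge1$.

For a fixed unit vector $\alpha\in\mathbb R^{K-1}$,
\[
\sum_k\alpha_k\ip{v_k}{e_k}=\sum_{j=2}^{K+1}\Bigl\langle d_j,\sum_{k<j}\alpha_ke_k\Bigr\rangle .
\]
The inner sums are predictable and have norm at most one, so this variable is $S$-subgaussian. By (N), $\sum_k\ip{v_k}{e_k}^2\le CSu$. Summing \eqref{e:norm} now gives
\begin{equation}\label{e:a}
\sum_k(a_k-m)^2\le CSu\log n .
\end{equation}

\ppart{The coefficients $b_k$}
At a single site $i$,
\[
h^{-1/2}\sum_k\alpha_kg_{k+1,i}v_{k,i}=\sigma_ih^{-1/2}\sum_k\alpha_kg_{k+1,i}-h^{-1/2}\sum_k\alpha_kM_{k,i}g_{k+1,i}.
\]
After centering, this variable is $C$-subgaussian. By independence of the sites and (N), the vector $(\ip{g_{k+1}}{v_k}/m)_k$ is within $C\sqrt u$ of its mean. By \eqref{e:w}, the $k$th coordinate of that mean is within $m\beta h$ of $mw_k$. By \eqref{e:proj}, $b_k$ differs from $\ip{g_{k+1}}{v_k}/m$ by at most $Cu/\sqrt n$. Using $\beta\le n^{1/10}$, we obtain
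\[
\sum_k(b_k-mw_k)^2\le C\bigl(u+n\beta^2h^2+Ku^2/n\bigr)\le Cu\log n .
\]

\ppart{The projection term}
With $F_j=\sum_{k<j}\Pi_kg_{k+1}$,
\[
\sum_k\ip{\Pi_kg_{k+1}}{v_k}=\sum_k\ip{\Pi_kg_{k+1}}{\Pi_kd_{k+1}}+\sum_{j=2}^K\ip{F_j}{d_{j+1}} .
\]
By \eqref{e:proj}, the first sum is at most $Cu\sum_k\sqrt{hs_{k+1}}\le Cu\sqrt S$ in absolute value. The variables $\ip{e_l}{g_j}$ with $l<j$ are independent $\mathcal N(0,h)$. Hence $|F_j|^2=\sum_{l<j}\ip{e_l}{W_{jh}-W_{lh}}^2\le Cu$ for all $j$. Stop the second sum at the first $j$ for which this bound fails. Since $F_j$ is $\cF_j$-measurable, the stopped sum is $CSu$-subgaussian. The second sum is therefore also at most $Cu\sqrt S$ in absolute value.

\ppart{The diagonal and unrevealed terms}
By Lemma~\ref{l:iid}, $|\sum_k\eta_k|\le C\sqrt{Ku/n}$ and $\sum_k\eta_k^2\le Cu/n$. Write $a_k^2=m^2+2m(a_k-m)+(a_k-m)^2$. Cauchy--Schwarz and \eqref{e:a} give
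\[
\Bigl|\sum_ka_k^2\eta_k\Bigr|\le C\bigl(\sqrt{nhu}+Su\log n\bigr).
\]
A Chernoff bound gives $|v_{K-1}|^2\le Cn\rho$. Given the site processes, $H_A(\Pi_{K-1}^\perp\sigma)$ is a centered Gaussian with variance at most $|v_{K-1}|^4/(2n)$. Its absolute value is thus at most $C\rho\sqrt{nu}\le Cu\log n$.

\ppart{Combining the bounds}
By \eqref{e:expand}, $H_A(\sigma)\ge\mathbf J-C(\sqrt{nhu}+Su\log n)$. Lemma~\ref{l:cancel} and Bernstein's inequality over the independent sites give
\[
\beta\mathbf J-\mathbf\Lambda\ge n\cP-C\beta\bigl(nh+\beta n\rho^2+\sqrt{nhuS}+\rho\sqrt{nu}+u\bigr).
\]
Each term in parentheses in these two bounds is $O(\bb\sqrt n\log^3n)$. The total error is $O(\bb^2\sqrt n\log^3n)$, which is at most $D/10$.
\end{proof}

\subsection{Verifying the desiderata}
Call $(A,\omega)$ \emph{regular} if the following hold:
\begin{itemize}
\item $\|A\|_{\rm op}\le3$ and $\|\omega\|_\infty\le n$;
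\item the conclusions of Proposition~\ref{p:energy};
\item if $\beta>1$, the bound $\mathbf\Lambda\ge-(C_1-1)n/\beta^2$.
\end{itemize}
For $C_1$ large, the last condition is overwhelming by Lemma~\ref{l:Lambda} and Bernstein's inequality, because $\sqrt{nu}\log n\le n/\beta^2$. Hence $(A,\omega)$ is regular with probability at least $1-e^{-4u}$.

\begin{lemma}[Stability]\label{l:stab}
Suppose $(A,\omega)$ and $(A,\tilde\omega)$ are regular and $\|\omega-\tilde\omega\|_\infty\le\delta$. Then $|U_{r_*}-\tilde U_{r_*}|\le n^{3K}e^S\delta$.
\end{lemma}

\begin{proof}
Let $\epsilon_k=\delta+|X_{kh}-\tilde X_{kh}|+\sum_{j\le\min(k,K-1)}|e_j-\tilde e_j|$, so that $\epsilon_0=\delta$ and $\|\Pi_k-\tilde\Pi_k\|_{\rm op}\le2\epsilon_k$. By \eqref{e:W} and regularity, the increments of $\beta W+B\circ t$ during step $k+1$ differ between the two runs by at most $n^2\epsilon_k$. Since $\Phi_x$ is $1$-Lipschitz, Gr\"onwall's inequality in \eqref{e:site} bounds the differences in $X_{(k+1)h}$ and in $d_{k+1}$ by $Cn^2e^{s_{k+1}}\epsilon_k$. The denominators defining $e_{k+1}$ are at least one, so the same bound holds for $e_{k+1}$. Thus $\epsilon_{k+1}\le n^3e^{s_{k+1}}\epsilon_k$, and the lemma follows by iteration.
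\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:des}]
Let $T=2\lceil e^{2u}\rceil\le e^{D/100}$. Call $(A,\omega)$ \emph{good} if it is regular and $\log Z(\beta A)\le n\cP+D/10$. For a good pair, \eqref{e:energy} gives
\[
\mathbf\Lambda\le\log\mu_{\beta A}(\sigma)+D/5 .
\]
Lemma~\ref{l:lik} then gives (d1). Since $D\le n/\beta^2$ when $1<\beta\le n^{1/10}$, the same inequality gives (d3).

For (d2), the condition on $Z$ does not involve the seed, so it needs no union bound over $j$. By Facts~\ref{f:conc} and~\ref{f:parisi}(2), it fails with probability at most
\[
\exp\bigl(-D^2/(100\beta^2n)\bigr)\le\exp(-\log^8n/100).
\]
Each $\omega_j$ has the law of $\omega$. Hence all the pairs $(A,\omega_j)$ are regular except with probability $(T+1)e^{-4u}\le e^{-u}$.

On this event, consecutive seeds are within $2\pi n/T$ of each other. By Lemma~\ref{l:stab}, each coordinate of $U_{r_*}-V$ then changes by at most $\epsilon=n^{4K}/T$ in one step. If two spins change in the step from $j$ to $j+1$, then two coordinates of $U_{r_*}-V$ lie in $[-\epsilon,\epsilon]$ for the seed $\omega_j$. Given $U_{r_*}$, the $V_i$ are independent and uniform on $(-1,1)$. A union bound shows that this happens for some $j$ with probability at most $Tn^2\epsilon^2\le e^{-u}$.

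Finally, $\omega_T=-\omega_0$ and $\Phi_x$ is odd. For a regular pair, negating the seed negates $W,X,U,V$ and every $e_k$. Hence $\tau_T=-\tau_0$ outside the null event of a tie.
\end{proof}

\section{Sampling near zero temperature}\label{s:cold}

Let $\beta_0=n^{3/32}$ and $\kappa=4C_1n/\beta_0^2$, and define
\[
\cT=\{\sigma:\mu_{\beta_0A}(\sigma)\ge e^{-\kappa}\},\qquad\mathcal L(z)=\{\sigma:H_A(\sigma)\ge\max H_A-zn/\beta_0\}.
\]

\begin{proposition}\label{p:cold}
With probability at least $1-e^{-\log^6n}$, the following hold.
\begin{enumerate}
\item For every $\beta\in[2\beta_0,\infty]$, $\mu_{\beta A}(\cT)\ge1-e^{-\kappa/2}$.
\item $\cT$ is contained in a single connected component of $\mathcal L(C_2)$.
\item $|\mathcal L(2\log n)|\le\exp(3n^{15/16}\log n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\beta_1=\beta_0^{1/3}$. On $\Omega_{\beta_0}\cap\Omega_{\beta_1}$, (d3) gives
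\begin{equation}\label{e:max}
\max_\sigma\mu_{\beta_iA}(\sigma)\ge e^{-C_1n/\beta_i^2}\qquad(i=0,1).
\end{equation}

\ppart{Part 1}
Let $z=\beta/\beta_0\in[2,\infty)$. Since $\mu_{\beta A}$ is proportional to $\mu_{\beta_0A}^z$, \eqref{e:max} gives $\mu_{\beta A}(\cT^c)\le e^{-\kappa(z-1)}e^{\kappa z/4}\le e^{-\kappa/2}$. Letting $z\to\infty$ covers $\beta=\infty$.

\ppart{Part 2}
For an orthogonal pair $x=(\sigma,\tau)$, let $\Psi_x(A)$ be the maximum, over hypercube paths from $\sigma$ to $\tau$, of the minimum of $\log\mu_{\beta_0A}$ on the path. This function is $L$-Lipschitz with $L=\beta_0\sqrt{2n}$. The set $\cK_x=\{A:\sigma,\tau\in\cT\}$ is convex and contains $\{\Psi_x\ge-\kappa\}$. Since $|\cT|\le e^\kappa$, we have $\sum_x\P(\cK_x)\le e^{2\kappa}$.

On the event $\cG^*$ from the proof of Lemma~\ref{l:partial}, taken at $\beta_0$, some orthogonal pair is joined by a path of good outputs. By (d3) this path lies in $\cT$, so $\sum_x\P(\Psi_x\ge-\kappa)\ge1/2$. By transitivity of the signed permutations,
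\[
\P(\Psi_x\ge-\kappa\mid\cK_x)\ge e^{-3\kappa}\qquad\text{for every }x.
\]
Apply Fact~\ref{f:conc} to the Gaussian measure conditioned on $\cK_x$. Its two tail bounds give
\[
\P\bigl(\Psi_x<-\kappa-2L\sqrt{6\kappa}\bigm|\cK_x\bigr)\le e^{-3\kappa}.
\]
Here $\kappa+2L\sqrt{6\kappa}\le C_2n$. Multiply by $\P(\cK_x)$ and sum over $x$. Except with probability $e^{-\kappa}$, every orthogonal pair in $\cT$ is joined inside $\{\log\mu_{\beta_0A}\ge-C_2n\}$. This set contains $\cT$, and it is contained in $\mathcal L(C_2)$ because $\log Z(\beta_0A)\ge\beta_0\max H_A$.

On $\Omega_{\beta_0}$, the set $\cT$ contains a path $\tau_0,\dots,\tau_T=-\tau_0$. By \eqref{e:ivt}, every point of $\cT$ is orthogonal to a point of this one path, and so is joined to it inside $\mathcal L(C_2)$.

\ppart{Part 3}
We have $n/\beta_1^2=n\beta_1/\beta_0=n^{15/16}$. By \eqref{e:max}, every $\sigma\in\mathcal L(2\log n)$ satisfies $\mu_{\beta_1A}(\sigma)\ge\exp(-(C_1+2\log n)n^{15/16})$. The bound follows because $\mu_{\beta_1A}$ has total mass one.
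\end{proof}

\section{Proof of main theorems}\label{s:final}

\begin{proof}[Proof of Theorem~\ref{t:wpi}]
Proposition~\ref{p:wpi} gives \eqref{e:wpi}. Write it as $\Var_\mu(f)\le C_*\cE_A(f)+\epsilon\osc(f)^2$. To deduce \eqref{e:typ} we use an entropy increment argument in the style of \cite{BDKY15}.

Let $F_k(\sigma)=\sqrt{P^k(\sigma,\cdot)}$, a unit vector in $\mathbb R^{2^n}$. Apply \eqref{e:wpi} to $\ip G{F_k}$, where $G$ is a standard Gaussian vector, and average over $G$. The maximum of $2^n$ squared standard Gaussians has mean $O(n)$. With variances and Dirichlet forms summed over coordinates, we obtain
\[
\Var_\mu(F_k)\le C_*\cE_A(F_k)+Cn\epsilon .
\]
Let $(\sigma_k)$ be the stationary chain, and let $\mathsf h_k\in[0,n]$ be the conditional entropy of $\sigma_k$ given $\sigma_0$. Then
\begin{align*}
\mathsf h_{k+1}-\mathsf h_k&=\E\KL\bigl(P^k(\sigma_1,\cdot)\,\|\,P^{k+1}(\sigma_0,\cdot)\bigr)\ge\E|F_k(\sigma_1)-F_{k+1}(\sigma_0)|^2\\
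&\ge\E|F_k(\sigma_1)-PF_k(\sigma_0)|^2=\ip{F_k}{(I-P^2)F_k}_\mu\ge\cE_A(F_k).
\end{align*}
Hence $\cE_A(F_k)\le n/N$ for some $k<N$. For this $k$, convexity and Cauchy--Schwarz give
\[
\sum_\sigma\mu(\sigma)\TV(P^k(\sigma,\cdot),\mu)\le\sum_{\sigma,\tau}\mu(\sigma)\mu(\tau)|F_k(\sigma)-F_k(\tau)|\le\sqrt{2C_*n/N+Cn\epsilon}\le e^{-\sqrt n}.
\]
The left side is nonincreasing in $k$, which proves \eqref{e:typ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The running times follow from the descriptions of the algorithms, since $\beta_0^2n^{3/4}=n^{15/16}$.

\ppart{Part 1 (annealing)}
We follow the reduction of \cite{HMRW25}. The case $\beta=0$ is trivial. Let $\mu_j$ and $P_j$ be the Gibbs measure and the kernel at inverse temperature $j\beta/n^2$. Except with probability $n^2e^{-\log^6n}+2e^{-n/4}$, we have $\|A\|_{\rm op}\le3$ and \eqref{e:wpi} at all $n^2$ temperatures. We may use the constants $C_*,\epsilon$ of the final temperature at every stage.

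The density $f=\mu_{j-1}/\mu_j$ satisfies $0\le f\le e^{3\beta/n}\le2$. Let $z_k=\Var_{\mu_j}(P_j^kf)$. Since $P_j^2\preceq P_j$ and $\osc(P_j^kf)\le2$, \eqref{e:wpi} gives $z_{k+1}\le z_k-(z_k-4\epsilon)/C_*$. As $z_0\le1$, reversibility gives
\[
\TV(\mu_{j-1}P_j^N,\mu_j)\le\sqrt{z_N}\le\sqrt{4\epsilon+e^{-N/C_*}} .
\]
Markov kernels contract total variation, so these errors add over the $n^2$ stages. Their sum is at most $e^{-2\sqrt n}$.

\ppart{Part 2 (all temperatures)}
For $\beta\le2\beta_0$, apply Part 1. Otherwise, work on the event of Proposition~\ref{p:cold} and the event of Part 1 at $2\beta_0$. Then $\sigma_0\in\cT$ with probability at least $1-e^{-2\sqrt n}-e^{-\kappa/2}$, with $\kappa$ as in \S\ref{s:cold}.

In that case the set searched by Algorithm~\ref{a:cold} contains $\mathcal L(C_2)$ and is contained in $\mathcal L(2\log n)$. The search therefore finishes without reaching its cap, and its list contains $\cT$. The last step samples $\mu_{\beta A}$ conditioned on a set of mass at least $1-e^{-\kappa/2}$. The total error is at most $e^{-2\sqrt n}+2e^{-\kappa/2}\le e^{-\sqrt n}$.
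\end{proof}

\end{document}
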